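\documentclass[journal,letterpaper]{IEEEtran}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\rk}{rk}
\newcommand{\F}{\mathbb F}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Fqn}{\mathbb F_{q^n}}
\newcommand{\Fqm}{\mathbb F_{q^m}}
\newcommand{\Fqnu}{\mathbb F_{q^\nu}}
\newcommand{\Gab}[1]{\mathsf{Gab}[#1]}
\newcommand{\Ball}[2]{\mathcal B_{#1}(#2)}
\newcommand{\rr}{\mathbf r}

\begin{document}

\title{Tight Bounds on List Decoding of Gabidulin Codes and Low-Rate Reed--Solomon Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Reed--Solomon code of length $N$ and degree $K$ has lists of polynomial size when more than $\sqrt{NK}$ agreements are required. For $K=N^\delta$, superpolynomial lists have been known only for about $N^{\sqrt\delta}$ agreements. We close this gap. For every $0<\delta<1$ and every fixed characteristic, we give explicit codes and received words with $N^{\Omega(\log C)}$ codewords at agreement $\sqrt{NK}/C$. Hence, the Johnson bound and the Guruswami--Sudan algorithm are optimal for these codes, up to a factor that grows arbitrarily slowly. The result follows from new bounds in rank metric. For families of Gabidulin codes of length $n$ and minimum rank distance $d$, whose rates are dense in $(0,1)$, we prove that the maximum list size at radius $d/2+j$ is $q^{\Theta((j+1)n)}$. In particular, it is $q^{\Theta(n^2)}$ at every relative radius beyond half the relative distance, where the known lists had size $q^{O(n)}$. For some of these codes, our lower bound equals the one that Wachter-Zeh obtained for specially designed non-linear codes.
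\end{abstract}

\begin{IEEEkeywords}
Gabidulin codes, Reed--Solomon codes, list decoding, Johnson bound, linearized polynomials
\end{IEEEkeywords}

\section{Introduction}\label{sec:intro}
\IEEEPARstart{G}{abidulin} codes \cite{Delsarte,Gabidulin,Roth} consist of the evaluations of linearized polynomials of bounded degree. They have the largest possible minimum distance in rank metric and are used for error control in network coding \cite{SKK}. Their counterparts in Hamming metric are the Reed--Solomon codes. For both classes, a basic question is how many codewords can lie in one ball, since no list decoder can be faster than the length of its output.

Consider a Reed--Solomon code of length $N$ whose polynomials have degree at most $K$. By the \emph{Johnson bound} \cite{Johnson}, only polynomially many codewords agree with a given word in more than $\sqrt{NK}$ positions, and the algorithm of Guruswami and Sudan \cite{GS} finds them. Limits for smaller agreement were studied by Justesen and H\o{}holdt \cite{JH} and by Guruswami and Rudra \cite{GR}. For $K=N^\delta$, the strongest result is due to Ben-Sasson, Kopparty and Radhakrishnan \cite{BKR}. They showed by a counting argument that there are superpolynomial lists at agreement about $N^{\sqrt\delta}$. The exponents between $\sqrt\delta$ and the Johnson exponent $(1+\delta)/2$ remained open.

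Recent work has clarified much of the picture at \emph{constant} rate. Over prime fields, Reed--Solomon codes can be list decoded up to capacity \cite{BCPZZ,Jeronimo,HKS}. In small characteristic this fails \cite{Zhu,AGG}. In particular, Alrabiah, Goyal and Guruswami \cite{AGG} found superpolynomial lists immediately beyond the Johnson radius at the rates $q^{-2}$ and $(1-q^{-1})^2$; see their paper for concurrent work on the first rate. Their construction has length $N=q^{4t}$ and guarantees $q^{t^2}/2$ codewords. If $q$ grows so that the rate $q^{-2}$ becomes $N^{\delta-1}$, then $t$ stays bounded and this number is polynomial in $N$. Thus, the gap left by \cite{BKR} is not affected.

In rank metric, Wachter-Zeh \cite{WZ} proved three bounds. Let $n$ be the length, $d$ the minimum rank distance and $\tau=d/2+j$ the radius. First, Gabidulin codes of $n\times n$ matrices over $\Fq$ have lists of size $q^{(2j+1)n-\tau^2}$, which is large only beyond the radius $n-\sqrt{n(n-d)}$. Second, no code has lists larger than $q^{O((j+1)n)}$. Third, there are non-linear codes with lists of size $q^{(j+1)(n-\tau)}$. She asked what happens for Gabidulin codes between the two radii, and pointed out the resemblance to the gap for Reed--Solomon codes. Raviv and Wachter-Zeh \cite{RW,RWcorr} then found Gabidulin codes with lists of size $q^{\Theta(n)}$ one step beyond unique decoding, and this was extended to other codes in \cite{TZ,SZ}. In contrast, for matrices that are far from square, certain subcodes of Gabidulin codes \cite{GWX} and Gabidulin codes with random evaluation points \cite{GXYZ,YZ} have short lists almost up to the minimum distance.

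The two gaps are linked. A linearized polynomial is also an ordinary polynomial, so a list for a Gabidulin code is a list for a Reed--Solomon code of length $N=q^n$. Under this correspondence, half the minimum rank distance becomes exactly the Johnson agreement $\sqrt{NK}$. However, a list of size $q^{O(n)}$ is only polynomial in $N$, and it is noted in \cite{RW} that the technique used there gives no useful bound for Reed--Solomon codes. What is needed is a list of size $q^{\omega(n)}$ close to half the minimum rank distance.

In this paper, we construct such lists explicitly. Our first bound shows that the list size at radius $d/2+j$ is $q^{\Theta((j+1)n)}$ for Gabidulin codes of square matrices whose rates are dense in $(0,1)$. The second bound shows that Gabidulin codes with $d=2g$, $g\mid n$ and $n\ge3g$ have lists of size $q^{(j+1)(n-\tau)}$ for $j<g/2$, as large as those of the non-linear codes from \cite{WZ}. The third bound removes all divisibility conditions on the length, at the price of an extension degree below $2n$. As a consequence, for \emph{every} $0<\delta<1$ there are Reed--Solomon codes with $K=N^\delta$ that have superpolynomial lists as soon as the agreement is $o(\sqrt{NK})$. For a dense set of values of $\delta$, the full-length codes have this property.

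All three bounds come from one operation. We start with a word at distance $d/2$ from a codeword, compose the error with a polynomial of $q$-degree $j$ on the left, and divide by a conjugate polynomial on the right. The received word stays fixed, the codeword changes, and the rank of the error grows by at most $j$. The use of subspace polynomials goes back to \cite{BKR}, and the case $j=0$ of our second bound is the explicit construction of \cite{RW}. A different combination of composition and division, with quadratic forms and ordinary polynomial division, is used in \cite{AGG}.

The remainder is organized as follows. Section~\ref{sec:prelim} collects facts on linearized polynomials and states the problem. Section~\ref{sec:gab} develops the construction and proves the three bounds for Gabidulin codes. Section~\ref{sec:rs} derives the bounds for Reed--Solomon codes. Section~\ref{sec:conclusion} compares the results with earlier bounds and lists what remains open.

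\section{Preliminaries}\label{sec:prelim}
\subsection{Finite Fields and Linearized Polynomials}
Throughout, $q$ is a prime power and $x^{[i]}=x^{q^i}$. Subspaces, dimensions and ranks are taken over $\Fq$, unless stated otherwise. A \emph{linearized polynomial} over $\Fqm$ is a polynomial $f(x)=\sum_i f_ix^{[i]}$ with $f_i\in\Fqm$. The largest $i$ with $f_i\ne0$ is its \emph{$q$-degree} $\deg_qf$.

We use the following standard facts \cite{Ore,LN}. Linearized polynomials induce $\Fq$-linear maps. With addition and the composition $f\circ W=f(W(x))$, they form a ring with identity $x$. The $q$-degree is additive under composition, so this ring has no zero divisors. For $W\ne0$, every $H$ can be written as $H=f\circ W+R$ with $R=0$ or $\deg_qR<\deg_qW$. For a subspace $\mathcal A$ of dimension $j$, the \emph{subspace polynomial}
\[
M_{\mathcal A}(x)=\prod_{a\in\mathcal A}(x-a)
\]
is linearized of $q$-degree $j$, and its coefficient of $x$ is non-zero.

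We write $f\equiv f' \pmod{x^{[g]}}$ if the coefficients of $x^{[0]},\dots,x^{[g-1]}$ in $f$ and $f'$ coincide. This relation is preserved by composition with a linearized polynomial on either side.

\begin{lemma}[Divisors and Multiples, \cite{Ore}]\label{lem:ore}
Let all polynomials be linearized over $\Fqm$, and let $W=\lambda M_{\mathcal A}$, where $\lambda\neq0$ and $\mathcal A\subseteq\Fqm$ has dimension $j$.
\begin{enumerate}
\item If $H$ vanishes on $\mathcal A$, then $H=f\circ W$ for a unique $f$.
\item If $H$ has no non-zero root in $\mathcal A$, then there are $U,V$ with $U\circ W+V\circ H=x$.
\item If $\deg_qW_1=j$, then there are non-zero $Z,Z_1$ of $q$-degree at most $j$ with $W\circ Z=W_1\circ Z_1$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
1) The remainder of $H$ on division by $W$ has degree less than $q^j$ and at least $q^j$ roots, so it is zero. Uniqueness holds because there are no zero divisors.

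2) Let $G$ be a monic polynomial of least $q$-degree of the form $U\circ W+V\circ H$. Division with remainder gives $W=W'\circ G$ and $H=H'\circ G$. Hence $G$ divides $W$ and $H$ as an ordinary polynomial. Its roots are therefore simple, lie in $\mathcal A$ and are roots of $H$. It follows that $G=x$.

3) On pairs of $q$-degree at most $j$, the map $(Z,Z_1)\mapsto W\circ Z-W_1\circ Z_1$ is $\Fq$-linear from a space of dimension $(2j+2)m$ to a space of dimension $(2j+1)m$. Take a non-zero element of its kernel. Both components are non-zero, since there are no zero divisors.
\end{IEEEproof}

\subsection{Gabidulin Codes and Reed--Solomon Codes}
The \emph{rank} of a vector in $\Fqm^n$ is the dimension of the span of its entries. The ball $\Ball{\tau}{\rr}$ consists of all $\mathbf c$ such that $\rr-\mathbf c$ has rank at most $\tau$.

\begin{definition}[Gabidulin Code, \cite{Gabidulin}]
Let $k\le n\le m$, and let $\alpha_1,\dots,\alpha_n$ be a basis of a subspace $\mathcal S\subseteq\Fqm$. The code $\Gab{n,k}$ on $\mathcal S$ consists of the words $(f(\alpha_1),\dots,f(\alpha_n))$, where $f$ is linearized over $\Fqm$ with $q$-degree less than $k$.
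\end{definition}

Different polynomials $f$ give different codewords, and the minimum rank distance is $d=n-k+1$. For any linearized polynomial $E$, the rank of its evaluation vector is $\dim E(\mathcal S)$. For $E$ over $\Fqn$, we put $\rk(E)=\dim E(\Fqn)$.

The \emph{Reed--Solomon code} of degree $K$ on a set $\mathcal S\subseteq\Fqm$ consists of the functions $\mathcal S\to\Fqm$ given by polynomials of degree at most $K$. Its length is $N=|\mathcal S|$, and it has \emph{full length} if $\mathcal S=\Fqm$. The Johnson bound states that at most
\begin{equation}\label{eq:johnson}
\frac{N(A-K)}{A^2-NK}\le N^2
\end{equation}
codewords agree with a given word in at least $A$ positions, for integers $K<N$ and $A>\sqrt{NK}$.

The next observation underlies the argument of \cite{BKR}.

\begin{lemma}[From Rank Metric to Hamming Metric]\label{lem:transfer}
Consider $\Gab{n,k}$ on $\mathcal S$, and let $N=q^n$ and $K=q^{k-1}$. Given $\rr\in\Fqm^n$, let $y\colon\mathcal S\to\Fqm$ be the linear map with $y(\alpha_i)=r_i$. Then at least $|\Gab{n,k}\cap\Ball{d/2+j}{\rr}|$ polynomials of degree at most $K$ agree with $y$ in at least $\sqrt{NK}/q^j$ points of $\mathcal S$.
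\end{lemma}
\begin{IEEEproof}
If the evaluation of $f$ lies in the ball, then the kernel of $y-f$ on $\mathcal S$ has dimension at least $n-d/2-j=(n+k-1)/2-j$. Moreover, $\deg f\le q^{k-1}$.
\end{IEEEproof}

\subsection{Problem Statement}
\begin{problem}[List Size Beyond Half the Minimum Distance]
For a Gabidulin code and a radius $\tau\ge d/2$, determine the order of $\log_q\ell(\tau)$, where
\[
\ell(\tau)=\max_{\rr\in\Fqm^n}\big|\Gab{n,k}\cap\Ball{\tau}{\rr}\big|.
\]
\end{problem}

For even $d$ and integers $0\le j<d/2$, the upper bound of \cite[Theorem~2]{WZ}, which holds for all rank-metric codes, reads
\begin{equation}\label{eq:upper}
\ell(d/2+j)\le1+4(j+1)\,q^{(2j+1)(n-d/2)}.
\end{equation}
Our task is to find matching lower bounds. By Lemma~\ref{lem:transfer}, these will also apply to Reed--Solomon codes.

\section{Lower Bounds on the List Size of Gabidulin Codes}\label{sec:gab}
\subsection{Many Codewords from One Codeword}
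Fix a subfield $\Fqnu\subseteq\Fqn$ and an integer $u\ge1$, and let $g=\gcd(u,\nu)$. For $a\in\Fqnu$ we write $a^*=a^{[u]}$. The elements with $a^*=a$ form the field $\F_{q^g}$. For a linearized polynomial $W$ over $\Fqnu$, let $W^*$ be obtained by applying $*$ to all coefficients. Then
\begin{equation}\label{eq:commute}
x^{[u]}\circ W=W^*\circ x^{[u]}.
\end{equation}
If $W$ has the root space $\mathcal A\subseteq\Fqnu$, then $W^*$ has the root space $\mathcal A^*=\{a^*:a\in\mathcal A\}$.

In the following definition, $Y$ describes the received word and $P$ describes one codeword close to it.

\begin{definition}[Seed]\label{def:seed}
A \emph{seed} consists of linearized polynomials $Y,P$ over $\Fqn$ and a subspace $\mathcal D\subseteq\Fqnu$ of dimension $\Delta\ge2g$ such that
\begin{enumerate}
\item[(S1)] $Y\circ W=W^*\circ Y$ for all linearized $W$ over $\Fqnu$,
\item[(S2)] $P\equiv cx\pmod{x^{[g]}}$ for some non-zero $c\in\Fq$,
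\item[(S3)] $Y-P$ vanishes on $\mathcal D$.
\end{enumerate}
\end{definition}

For an integer $0\le j<g/2$, let $\mathcal W_j$ be the set of all polynomials $W=\lambda M_{\mathcal A}$, where $\lambda\in\Fqnu$ is non-zero and
\begin{equation}\label{eq:goodA}
\mathcal A\subseteq\mathcal D,\qquad\dim\mathcal A=j,\qquad\mathcal A\cap\mathcal A^*=\{0\}.
\end{equation}
We show that each $W\in\mathcal W_j$ gives a codeword close to $Y$, that few $W$ give the same codeword, and that $\mathcal W_j$ is large.

\begin{lemma}[Construction of Codewords]\label{lem:construct}
For every $W\in\mathcal W_j$ there is a unique linearized polynomial $f_W$ over $\Fqn$ with
\begin{equation}\label{eq:fW}
f_W\circ W=W^*\circ P.
\end{equation}
It satisfies $\deg_qf_W=\deg_qP$ and
\[
\rk(Y-f_W)\le\rk(Y-P)+j.
\]
\end{lemma}
\begin{IEEEproof}
Let $\mathcal A$ be the root space of $W$. For $a\in\mathcal A$, properties (S3) and (S1) give
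\[
W^*(P(a))=W^*(Y(a))=Y(W(a))=0.
\]
By Lemma~\ref{lem:ore}, part~1, there is a unique $f_W$ satisfying \eqref{eq:fW}. Its $q$-degree is that of $P$, since $W$ and $W^*$ have the same $q$-degree. Subtracting \eqref{eq:fW} from (S1), we obtain
\[
(Y-f_W)\circ W=W^*\circ(Y-P).
\]
Thus, $Y-f_W$ maps $W(\Fqn)$ onto a space of dimension at most $\rk(Y-P)$. The subspace $W(\Fqn)$ has codimension $j$ in $\Fqn$, which gives the bound on the rank.
\end{IEEEproof}

\begin{lemma}[Coinciding Codewords]\label{lem:distinct}
Let $W,W_1\in\mathcal W_j$ and $f_W=f_{W_1}$. Then $W_1(x)=W(\gamma x)$ for a non-zero $\gamma\in\F_{q^g}$.
\end{lemma}
\begin{IEEEproof}
Let $f=f_W=f_{W_1}$. By \eqref{eq:fW} and (S2),
\[
f\circ W\equiv cW^*,\qquad f\circ W_1\equiv cW_1^*\pmod{x^{[g]}}.
\]
By Lemma~\ref{lem:ore}, part~3, there are non-zero $Z,Z_1$ of $q$-degree at most $j$ with
\begin{equation}\label{eq:Z1}
W\circ Z=W_1\circ Z_1.
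\end{equation}
Composing \eqref{eq:Z1} with $f$ on the left shows that $W^*\circ Z$ and $W_1^*\circ Z_1$ are congruent modulo $x^{[g]}$. Both have $q$-degree at most $2j<g$, and therefore
\begin{equation}\label{eq:Z2}
W^*\circ Z=W_1^*\circ Z_1.
\end{equation}

By \eqref{eq:goodA}, the polynomials $W$ and $W^*$ have no common non-zero root. Lemma~\ref{lem:ore}, part~2, gives $U,V$ with $U\circ W+V\circ W^*=x$. Put $G=U\circ W_1+V\circ W_1^*$. Then \eqref{eq:Z1} and \eqref{eq:Z2} imply
\[
Z=(U\circ W+V\circ W^*)\circ Z=G\circ Z_1.
\]
We insert this into \eqref{eq:Z1} and \eqref{eq:Z2} and cancel $Z_1$ on the right:
\[
W\circ G=W_1,\qquad W^*\circ G=W_1^*.
\]
Since $W$ and $W_1$ have the same $q$-degree, $G=\gamma x$ with $\gamma\ne0$. Let $w,w_1\in\Fqnu$ be the coefficients of $x$ in $W$ and $W_1$, which are non-zero. The two equations give $\gamma=w_1/w$ and $\gamma=w_1^*/w^*$. Hence $\gamma\in\Fqnu$ and $\gamma^*=\gamma$, that is, $\gamma\in\F_{q^g}$.
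\end{IEEEproof}

\begin{lemma}[Number of Root Spaces]\label{lem:count}
For $0\le j<g/2$, at least $q^{j(\Delta-j-1)}$ subspaces $\mathcal A$ satisfy \eqref{eq:goodA}.
\end{lemma}
\begin{IEEEproof}
This is clear for $j=0$, so let $j\ge1$. For a non-zero pair $(\alpha,\beta)\in\Fq^2$, the linear map $a\mapsto\alpha a+\beta a^*$ has at most $q^g$ roots in $\Fqnu$, because the quotient of two non-zero roots is fixed by $*$. Up to scalar multiples, there are $q+1$ such pairs. Hence, for a subspace $\mathcal T$ of dimension at most $2i$, there are at most $(q+1)q^{2i+g}$ elements $a\in\Fqnu$ for which $a$ and $a^*$ are linearly dependent modulo $\mathcal T$.

Choose $a_1,\dots,a_j\in\mathcal D$ independently and uniformly. We apply this bound to $a_{i+1}$ and the span $\mathcal T$ of $a_1,a_1^*,\dots,a_i,a_i^*$. The probability that $a_1,a_1^*,\dots,a_j,a_j^*$ are linearly dependent is thus at most
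\[
\sum_{i=0}^{j-1}(q+1)q^{2i+g-\Delta}=\frac{q^{2j}-1}{q-1}\,q^{g-\Delta}<q^{2j-g}\le\frac12,
\]
where we used $\Delta\ge2g$ and $2j<g$. If these $2j$ elements are independent, then the span of $a_1,\dots,a_j$ satisfies \eqref{eq:goodA}. A subspace of dimension $j$ has at most $q^{j^2}$ ordered bases. We obtain at least $\frac12q^{j\Delta-j^2}\ge q^{j(\Delta-j-1)}$ subspaces.
\end{IEEEproof}

\begin{proposition}[List from a Seed]\label{prop:seed}
Let a seed and an integer $0\le j<g/2$ be given. Then there are at least
\[
q^{j(\Delta-j-1)+\nu-g}
\]
linearized polynomials $f$ over $\Fqn$ with $\deg_qf=\deg_qP$ and $\rk(Y-f)\le\rk(Y-P)+j$.
\end{proposition}
\begin{IEEEproof}
By Lemma~\ref{lem:count}, $|\mathcal W_j|\ge(q^\nu-1)q^{j(\Delta-j-1)}$. By Lemma~\ref{lem:distinct}, at most $q^g-1$ elements of $\mathcal W_j$ give the same polynomial $f_W$. The claim follows from Lemma~\ref{lem:construct} and $(q^\nu-1)/(q^g-1)\ge q^{\nu-g}$.
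\end{IEEEproof}

\subsection{A Bound for All Rates}
It remains to find seeds for which $\rk(Y-P)$ is half the minimum distance. Our first seed uses the automorphism of order two of $\Fqn$. In this subsection and the next one, $m$ is any multiple of $n$, and the Gabidulin code is defined on $\mathcal S=\Fqn$. This includes every Gabidulin code with $m=n$ and the given values of $n$ and $k$.

\begin{theorem}[Bound I: All Rates]\label{thm:allrates}
Let $n=2gh$ with $g\ge1$ and odd $h\ge3$. Let $b(z)=\sum_ib_iz^i\in\Fq[z]$ be a monic divisor of $z^h-1$ of degree $e<h$ with $b(1)=0$, and put
\[
B(x)=\sum_{i=0}^eb_ix^{[2gi]}.
\]
Let $k=2ge+1$, so that $d=n-2ge$, and let $\rr$ be the evaluation of $B(x)^{[n/2]}$. Then, for all integers $0\le j<g/2$,
\[
\big|\Gab{n,k}\cap\Ball{d/2+j}{\rr}\big|\ge q^{(j+1)g}=q^{(j+1)n/(2h)}.
\]
\end{theorem}
\begin{IEEEproof}
Take $\nu=2g$ and $u=n/2=gh$. Since $h$ is odd, $\gcd(u,\nu)=g$. We claim that
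\[
Y=x^{[u]}\circ B,\qquad P=B,\qquad\mathcal D=\F_{q^{2g}}
\]
is a seed with $\Delta=2g$. The polynomial $x^{[2g]}$ commutes with every linearized polynomial over $\F_{q^{2g}}$, and so do the scalars in $\Fq$. Hence $B$ commutes with these polynomials, and (S1) follows from \eqref{eq:commute}. Property (S2) holds with $c=b_0$, which is non-zero because $b(z)$ divides $z^h-1$. For $a\in\mathcal D$ we have $B(a)=b(1)a=0$, which gives (S3).

Next, we show that $\rk(Y-P)\le d/2$. A factorization $z^h-1=b'(z)b(z)$ gives $x^{[n]}-x=B'\circ B$, where $B'$ is formed from $b'$ in the same way as $B$ from $b$. Thus, $B$ has $q^{2ge}$ distinct roots in $\Fqn$, and its image $\mathcal V=B(\Fqn)$ has dimension $d$. Write $\bar v=v^{[u]}$ for $v\in\Fqn$; this map is an involution. The space $\mathcal V$ is closed under $v\mapsto\bar v$ and under multiplication by $\F_{q^{2g}}$, since $B$ commutes with these operations. Let $\mathcal V_0=\{v\in\mathcal V:\bar v=v\}$, and choose $\omega\in\F_{q^{2g}}$ with $\bar\omega\ne\omega$. For every $v\in\mathcal V$,
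\[
(\omega-\bar\omega)v=(\omega v+\bar\omega\bar v)-\bar\omega(v+\bar v)\in\mathcal V_0+\bar\omega\mathcal V_0.
\]
Therefore, $\dim\mathcal V_0\ge d/2$. The image of $Y-P$ is the image of $\mathcal V$ under $v\mapsto\bar v-v$, whose kernel is $\mathcal V_0$. Hence $\rk(Y-P)\le d/2$.

Since $\deg_qP=k-1$, Proposition~\ref{prop:seed} gives at least $q^{j(2g-j-1)+g}\ge q^{(j+1)g}$ codewords in the ball.
\end{IEEEproof}

Together with \eqref{eq:upper}, this determines the order of the exponent at all radii from $d/2$ up to the minimum distance.

\begin{corollary}[Order of the List Size]\label{cor:order}
For the codes of Theorem~\ref{thm:allrates} and all integers $0\le j<d/2$,
\[
\frac{(j+1)n}{4h^2}\le\log_q\ell(d/2+j)\le3(j+1)n.
\]
\end{corollary}
\begin{IEEEproof}
The upper bound follows from \eqref{eq:upper}, since $\log_q(5(j+1))\le(j+1)n$. For $j<g/2$, the lower bound follows from Theorem~\ref{thm:allrates}. For larger $j$, we use the smaller ball with $j_0=\lceil g/2\rceil-1$. It contains at least $q^{g^2/2}$ codewords, and $g^2/2=n^2/(8h^2)\ge(j+1)n/(4h^2)$ because $j+1\le n/2$.
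\end{IEEEproof}

The choice $b(z)=z-1$ is always possible and gives a rate close to $1/h$. Other divisors give all remaining rates.

\begin{lemma}[Density of the Rates]\label{lem:dense}
For every $q$, every $0<R<1$ and every $\varepsilon>0$, there are $h\ge1/\varepsilon$ and $b(z)$ as in Theorem~\ref{thm:allrates} with $R-\varepsilon\le e/h<R$.
\end{lemma}
\begin{IEEEproof}
Let $h=1+q+\dots+q^{s-1}$, where $s\ge3$ is odd and so large that $s/h<\min\{\varepsilon,R\}$. Then $h$ is odd. It divides $q^s-1$, so all irreducible factors of $z^h-1$ over $\Fq$ have degree at most $s$. Start with $z-1$, and multiply by further irreducible factors as long as the degree stays below $Rh$. The final degree $e$ satisfies $e<Rh\le e+s$.
\end{IEEEproof}

\begin{corollary}[Lists of Size $q^{\Omega(n^2)}$]\label{cor:quadratic}
For every $q$, every $0<R<1$ and every $\varepsilon>0$, there is an $h$ such that for all multiples $n$ of $2h$, the code $\Gab{n,\lceil Rn\rceil}$ on $\Fqn$ satisfies
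\[
\ell\Big(\Big(\frac{1-R}{2}+\varepsilon\Big)n\Big)\ge q^{n^2/(8h^2)}.
\]
\end{corollary}
\begin{IEEEproof}
Take $h$ and $b(z)$ from Lemma~\ref{lem:dense}, and let $g=n/(2h)$. Since $2ge<Rn$, the code contains $\Gab{n,2ge+1}$. Apply Theorem~\ref{thm:allrates} to this subcode with $j=\lceil g/2\rceil-1$. The list has size at least $q^{g^2/2}$, and the radius is at most
\[
\frac{(1-R+\varepsilon)n}{2}+\frac{n}{4h}\le\Big(\frac{1-R}{2}+\varepsilon\Big)n.\tag*{\IEEEQEDhere}
\]
\end{IEEEproof}

\begin{remark}[Subcodes]
If we translate a list by a uniformly random codeword, then on average a fraction $|\mathsf C|/|\Gab{n,k}|$ of it falls into any given subset $\mathsf C$ of the code. For $m=n$ in Corollary~\ref{cor:quadratic}, every subcode whose rate is within $1/(16h^2)$ of the full rate therefore still has lists of size $q^{n^2/(16h^2)}$. For these square codes, short lists cannot be obtained by passing to a subcode of almost the same rate, as is done for $m\gg n$ in \cite{GWX}.
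\end{remark}

\subsection{A Bound Matching the Non-Linear Construction}
For $\tau\le n/2$, it is shown in \cite[Theorem~4]{WZ} that some non-linear code of minimum rank distance at least $d$ has a list of size $q^{(n-\tau)(\tau-\lfloor(d-1)/2\rfloor)}$. Our second seed shows that Gabidulin codes attain this value.

\begin{theorem}[Bound II: Distance Twice a Divisor]\label{thm:trace}
Let $n=gh$ with $g\ge1$ and $h\ge3$. Let $k=n-2g+1$, so that $d=2g$, and let $\rr$ be the evaluation of $x^{[n-g]}$. Then, for $\tau=d/2+j$ and all integers $0\le j<g/2$,
\[
\big|\Gab{n,k}\cap\Ball{\tau}{\rr}\big|\ge q^{(j+1)(n-\tau)}.
\]
\end{theorem}
\begin{IEEEproof}
Take $\nu=n$ and $u=n-g$, so that $\gcd(u,\nu)=g$. Let
\[
Y=x^{[n-g]},\qquad P=-\sum_{i=0}^{h-2}x^{[ig]}.
\]
Then $Y-P$ is the trace from $\Fqn$ onto $\F_{q^g}$. It has rank $g=d/2$, and its kernel $\mathcal D$ has dimension $\Delta=n-g\ge2g$. Property (S1) is \eqref{eq:commute}, (S2) holds with $c=-1$, and (S3) holds by the choice of $\mathcal D$. Moreover, $\deg_qP=n-2g=k-1$. The exponent in Proposition~\ref{prop:seed} is
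\[
j(n-g-j-1)+n-g=(j+1)(n-g-j).\tag*{\IEEEQEDhere}
\]
\end{IEEEproof}

For $j=0$, the list in Theorem~\ref{thm:trace} is the one from \cite{RW}. For $j>0$, the error polynomials $Y-f_W$ have $q$-degree $n-g$, but we require only a root space of dimension $n-g-j$ in $\Fqn$. The constructions in \cite{BKR,WZ,RW} use subspace polynomials as errors, so that all roots lie in the field. Giving up $j$ dimensions of roots is what makes the larger lists possible.

As an example, consider $\Gab{600,201}$ over $\F_{2^{600}}$, which has $d=400$. The lower bound of \cite[Theorem~1]{WZ} is trivial for $200\le\tau\le250$. At radius $\tau=210$, Theorem~\ref{thm:trace} gives $2^{4290}$ codewords, and \eqref{eq:upper} allows at most $2^{8406}$.

\subsection{A Bound for All Lengths}
If the evaluation points may be chosen, no divisibility condition is needed. We lengthen the code of Theorem~\ref{thm:allrates} by composing with a fixed polynomial.

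\begin{theorem}[Bound III: All Lengths]\label{thm:alllengths}
Let $h\ge3$ be odd, and let $1\le k\le n$ and $d=n-k+1$ satisfy
\begin{equation}\label{eq:lengthcond}
\frac{h}{h-1}\,d+2h\le n.
\end{equation}
Put $g=\lceil d/(2h-2)\rceil$. Then there are an extension degree $m$ with $n\le m<2n$, a code $\Gab{n,k}$ over $\Fqm$ and a word $\rr$ such that for all integers $0\le j<g/2$,
\[
\big|\Gab{n,k}\cap\Ball{d/2+h-1+j}{\rr}\big|\ge q^{(j+1)g}.
\]
\end{theorem}
\begin{IEEEproof}
Let $n_0=2gh$ and $d_0=n_0-2g$. Then $d\le d_0<d+2(h-1)$, and $n_0\le n$ by \eqref{eq:lengthcond}. Apply Theorem~\ref{thm:allrates} over $\F_{q^{n_0}}$ with $b(z)=z-1$. It gives a linearized polynomial $Y$, independent of $j$, and at least $q^{(j+1)g}$ linearized polynomials $f$ with $\deg_qf\le2g$ and
\begin{equation}\label{eq:shortlist}
\dim\,(Y-f)(\F_{q^{n_0}})\le d_0/2+j.
\end{equation}

Let $m$ be the least multiple of $n_0$ with $m\ge n$, and let $t=n-n_0$. Then $m<2n$ and $m-t\ge n_0$. Choose a subspace $\mathcal U\subseteq\Fqm$ of dimension $m-t$ that contains $\F_{q^{n_0}}$. By Lemma~\ref{lem:ore}, part~1, we have $x^{[m]}-x=L\circ M_{\mathcal U}$ with $\deg_qL=t$. Since $x^{[m]}-x$ commutes with $M_{\mathcal U}$,
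\[
M_{\mathcal U}\circ L\circ M_{\mathcal U}=(x^{[m]}-x)\circ M_{\mathcal U},
\]
and therefore $M_{\mathcal U}\circ L=x^{[m]}-x$. It follows that $L(\Fqm)\subseteq\mathcal U$. The kernel of $L$ on $\Fqm$ has dimension at most $t$, so it has dimension exactly $t$ and $L(\Fqm)=\mathcal U$. Hence
\[
\mathcal S=\{a\in\Fqm:L(a)\in\F_{q^{n_0}}\}
\]
has dimension $n_0+t=n$, and $L(\mathcal S)=\F_{q^{n_0}}$.

Consider $\Gab{n,k}$ on $\mathcal S$, and let $\rr$ be the evaluation of $Y\circ L$. The polynomials $f\circ L$ are distinct and have $q$-degree at most $2g+t=n-d_0\le k-1$. By \eqref{eq:shortlist}, their evaluations have rank distance at most $d_0/2+j<d/2+h-1+j$ from $\rr$.
\end{IEEEproof}

\section{Lower Bounds on the List Size of Reed--Solomon Codes}\label{sec:rs}
\subsection{Codes of Full Length}
The received word in the next theorem is the $\sqrt N$-th power of a codeword. For $b(z)=z-1$, it is simply $(x^K-x)^{\sqrt N}$.

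\begin{theorem}[Full-Length Codes]\label{thm:rsfull}
Let $g,h,e$ and $B(x)$ be as in Theorem~\ref{thm:allrates}, and let $N=q^{2gh}$ and $K=N^{e/h}$. For every integer $0\le j<g/2$, at least
\[
N^{(j+1)/(2h)}
\]
polynomials over $\F_N$ of degree at most $K$ agree with $B(x)^{\sqrt N}$ in at least $\sqrt{NK}/q^j$ points of $\F_N$.
\end{theorem}
\begin{IEEEproof}
Apply Lemma~\ref{lem:transfer} to Theorem~\ref{thm:allrates} with $m=n$. Here, $q^{k-1}=q^{2ge}=K$ and $q^{(j+1)g}=N^{(j+1)/(2h)}$.
\end{IEEEproof}

For fixed $h$ and $b(z)$, the list is superpolynomial as soon as $j\to\infty$, however slowly. By Lemma~\ref{lem:dense}, the exponents $e/h$ are dense in $(0,1)$. For an arbitrary exponent, we obtain the following statement, in which \cite{BKR} has $\sqrt\delta$ in place of $(1+\delta)/2$.

\begin{corollary}[The Johnson Exponent Is Tight]\label{cor:rsexp}
For every $q$, every $0<\delta<1$ and every $\varepsilon>0$, there is an $h$ with the following property. For all $N=q^n$ with $2h\mid n$, there is an explicit function $y\colon\F_N\to\F_N$ that agrees with at least
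\[
N^{(\log_qN)/(8h^2)}
\]
polynomials of degree less than $N^\delta$, each in at least $N^{(1+\delta)/2-\varepsilon}$ points.
\end{corollary}
\begin{IEEEproof}
Use Corollary~\ref{cor:quadratic} with $R=\delta$ and $m=n$. The polynomials in its list have $q$-degree at most $\lceil\delta n\rceil-1<\delta n$. The kernel of each error has dimension at least $((1+\delta)/2-\varepsilon)n$.
\end{IEEEproof}

By \eqref{eq:johnson}, the exponent $(1+\delta)/2$ cannot be increased.

\begin{remark}[Very Small Degree]
Theorem~\ref{thm:rsfull} also allows $h$ to grow. Take $b(z)=z-1$ and $j=\lceil g/2\rceil-1$. Then $K=q^{2g}$, and at least $q^{g^2/2}$ polynomials have agreement at least $\sqrt N\,K^{1/4}$. This list is superpolynomial in $N$ whenever $g/h\to\infty$. Thus, a degree $K=2^{\omega(\sqrt{\log N})}$ already suffices for superpolynomial lists with more than $\sqrt N$ agreements.
\end{remark}

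\subsection{Codes on Subspaces}
If the evaluation set is a subspace of a slightly larger field, then every exponent $\delta$ and every large length $q^n$ can be reached, with an arbitrarily slowly growing loss in the agreement.

\begin{theorem}[Every Exponent]\label{thm:rsall}
Let $0<\delta<1$, and fix an odd integer $h>1/\delta$. For every $q$ and all sufficiently large $n$, there are a set $\mathcal S$ of $N=q^n$ points in an extension field $\F$ of $\Fq$ with $|\F|<N^2$, and a function $y\colon\mathcal S\to\F$, with the following property. For every integer $0\le j<(1-\delta)n/(4h)$, at least
\[
N^{(j+1)(1-\delta)/(2h)}
\]
polynomials of degree at most $N^\delta$ agree with $y$ in at least $N^{(1+\delta)/2}/q^{h+j}$ points of $\mathcal S$.
\end{theorem}
\begin{IEEEproof}
Let $k=\lfloor\delta n\rfloor+1$, so that $(1-\delta)n\le d<(1-\delta)n+1$. Since $\delta h>1$, we have $h\ge3$ and $(1-\delta)h/(h-1)<1$. Therefore, \eqref{eq:lengthcond} holds for large $n$. In Theorem~\ref{thm:alllengths}, we have $g\ge(1-\delta)n/(2h)$, which gives the range of $j$ and the size of the list. By Lemma~\ref{lem:transfer}, the polynomials have degree at most $q^{k-1}\le N^\delta$, and their agreement is at least
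\[
q^{n-d/2-h+1-j}\ge N^{(1+\delta)/2}/q^{h+j}.\tag*{\IEEEQEDhere}
\]
\end{IEEEproof}

In other words, let $q$ and $\delta$ be fixed and let $K=N^\delta$. At agreement $\sqrt{NK}/C$, these codes have lists of size $N^{\Omega(\log C)}$, for all $C$ between a constant and a fixed power of $N$. No algorithm that lists all codewords with agreement $o(\sqrt{NK})$ can run in time polynomial in $N$ and the field size.

\section{Interpretation and Conclusion}\label{sec:conclusion}
Table~\ref{tab:compare} places the new bounds next to the earlier ones.

\begin{table}[t]
\caption{Comparison of Bounds}\label{tab:compare}
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{ll}
\hline
\multicolumn{2}{l}{\emph{Gabidulin codes, $m=n$, radius $\tau=d/2+j$: value of $\log_q\ell$}}\\
Lower bound, \cite{WZ} & $(2j+1)n-\tau^2$\\
Lower bound, certain codes, \cite{RW} & $\Theta(n)$\\
Lower bound, Theorem~\ref{thm:allrates}, fixed $h$ & $\Omega((j+1)n)$\\
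Lower bound, Theorem~\ref{thm:trace} & $(j+1)(n-\tau)$\\
Upper bound, \cite{WZ} & $(2j+1)(n-d/2)+O(\log n)$\\
\hline
\multicolumn{2}{l}{\emph{Reed--Solomon codes, $K=N^\delta$: agreement}}\\
Superpolynomial lists, \cite{BKR} & about $N^{\sqrt\delta}$\\
Superpolynomial lists, Theorem~\ref{thm:rsall} & any $o(N^{(1+\delta)/2})$\\
Polynomial lists, \eqref{eq:johnson} & more than $N^{(1+\delta)/2}$\\
\hline
\end{tabular}
\end{table}

For the Gabidulin codes considered here, the logarithm of the list size grows by an amount proportional to $n$ for each additional error beyond half the minimum distance, on average. This is the fastest growth that any rank-metric code can have, up to a constant factor. Linearity, optimal distance and the algebraic structure of Gabidulin codes do not prevent it. In particular, the radius $n-\sqrt{n(n-d)}$ is not a threshold for the order of $\log_q\ell$ for these codes, since the order $n^2$ is reached long before it.

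For Reed--Solomon codes, the same lists show that the Johnson bound is the true threshold for polynomial list size at degree $N^\delta$, up to an arbitrarily slowly growing factor. The parallel between the two gaps that was drawn in \cite{WZ} is therefore more than an analogy: both are closed by the same polynomials.

Three questions remain. First, our results for $m=n$, and for Reed--Solomon codes of full length, need a suitable subfield. We do not know whether they hold when the extension degree $n$ is prime. Second, at the constant rates treated in \cite{AGG}, superpolynomial lists occur already at agreement $(1-o(1))\sqrt{NK}$. We have not reached this precision for $K=N^\delta$, and it is open whether a constant fraction of $\sqrt{NK}$ admits superpolynomial lists there. Third, for $1\ll j\ll n$, the exponents in Theorem~\ref{thm:trace} and in \eqref{eq:upper} differ asymptotically by a factor of two. It would be interesting to know which of them is correct for Gabidulin codes.

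\end{document}
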